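\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tX}{\widetilde X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\rt}{\varnothing}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}

\title{Infinite folding sequences and products of\\ locally finite trees}
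\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the fundamental group of a compact non-positively curved VH square
complex acts freely, with undistorted orbits, on a product of two locally finite
trees. In particular closed hyperbolic surface groups do, which answers a question
of Fisher, Larsen, Spatzier and Stover. The actions can be viewed as obtained from the two dual
trees of the complex by infinitely many Stallings' folds, chosen at random.
\end{abstract}

\section{Introduction}

A family of disjoint hyperplanes in a CAT(0) cube complex is dual to a tree
\cite{Sag95}. When all the hyperplanes can be sorted into finitely many invariant
families of this kind, the complex embeds equivariantly in a product of trees. In
this way right-angled Artin groups, right-angled Coxeter groups and surface groups
act properly on finite products of trees. These trees usually have vertices of
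infinite valence. A proper action on a product of \emph{locally finite} trees is
much harder to find. The familiar examples are the lattices, arithmetic or not
\cite{BuMo00,Wis07}, and their subgroups.

Fisher, Larsen, Spatzier and Stover \cite{FLSS18} asked whether the fundamental
group of a closed hyperbolic surface acts freely and properly on a finite product
of trees of bounded valence. They found restrictions on such actions, and gave an
arithmetic criterion for their existence in terms of representations in positive
characteristic. Button \cite{But19} gave evidence for a positive answer, and also
evidence that many right-angled Artin groups have no such action. Brody, Fisher, Mj
and van Limbeek \cite{BFML23} related the $p$-adic version of the problem to a
question of Greenberg and Shalom on commensurators. To our knowledge no such action
of a closed hyperbolic surface group has been constructed, on any number of trees.

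We show that two trees suffice, for a class of groups much larger than surface
groups. Let $T_{q+1}$ be the regular tree of valence $q+1$. All distances are
measured in $1$-skeleta.

\begin{theorem}\label{thm:main}
Let $X$ be a compact connected non-positively curved VH square complex, and let
$0<\eps<1$. For every sufficiently large $q$ there are an action of $\pi_1X$ on
$T_{q+1}\times T_{q+1}$ preserving the factors, and an equivariant combinatorial
map $F:\tX\to T_{q+1}\times T_{q+1}$, such that
\[ (1-\eps)\,d(x,y)\le d(F(x),F(y))\le d(x,y) \]
for all vertices $x,y$ of $\tX$. In particular the action is free and proper, and
its orbit maps are quasi-isometric embeddings.
\end{theorem}

The group $\pi_1X$ is not assumed to be hyperbolic or residually finite.

\begin{corollary}\label{cor:examples}
Each of the following groups acts freely, with undistorted orbits, on a product of
two regular trees of finite valence:
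\begin{enumerate}
\item the fundamental group of a closed surface of negative Euler characteristic;
\item the right-angled Artin group of a finite bipartite graph, for instance
$\Z^2*\Z$ or $(F_2\times F_2)*\Z$.
\end{enumerate}
\end{corollary}

Two non-trivial normal subgroups of a hyperbolic surface group always have
non-trivial intersection. Commensurated subgroups behave differently.

\begin{corollary}\label{cor:comm}
The fundamental group of a closed surface of negative Euler characteristic has two
infinite commensurated subgroups whose intersection is trivial.
\end{corollary}

The difficulty is already visible when $X$ is a wedge of a horizontal loop $a$ and
a vertical loop $e$. On the first tree we would like $a$ to fix a vertex $o$, and
$e$ to move $o$ to a neighbour. If the tree is locally finite, then some power
$a^n$ fixes $eo$, and so $e^{-1}a^ne$ fixes $o$. Thus two vertical edges are lost.
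Together with $a$, this element generates a larger group fixing $o$. That group has
a finite index subgroup fixing $eo$, which causes further losses, and so on
forever. Each round can be made to affect only long paths. We have to show that the
losses from all rounds together remain a small proportion of the length.

This can be phrased in terms of folding. Stallings \cite{Sta83,Sta91} decomposed maps of
graphs and of $G$-trees into elementary identifications of edges. Beeker and
Lazarovich \cite{BeLa18} extended this to CAT(0) cube complexes, where a fold
identifies hyperplanes. Their key idea is that the distortion of an action can be
controlled by following it along a folding sequence, in which pairs of hyperplanes
are identified from the innermost outwards. When hyperplane stabilizers are
finitely generated the sequence is finite. They deduce, for example, that a proper
action of a finitely presented group on a CAT(0) square complex with finitely
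generated hyperplane stabilizers is undistorted \cite[Theorem 1.2]{BeLa18}.

Our actions can also be described by folding sequences. For surface groups the sequence cannot be
finite, since an infinite commensurated subgroup of infinite index is not finitely
generated. In place of termination we have a convergent estimate. Identified pairs of
hyperplanes are sorted by how deeply other identified pairs are nested between
them, and we show that a weighted count of the pairs of depth $n$ can be made to
decay exponentially in $n$. This is done for one family of hyperplanes at a time.
Let $v(x,y)$ be the number of vertical edges on a geodesic from $x$ to $y$.

\begin{theorem}\label{thm:onetree}
Let $X$ be as in Theorem \ref{thm:main} and let $\eps>0$. For every sufficiently
large $q$ there are an action of $\pi_1X$ on $T_{q+1}$ and an equivariant map $f$
from the vertices of $\tX$ to those of $T_{q+1}$, such that the endpoints of a
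horizontal edge have the same image, the endpoints of a vertical edge have adjacent
images, and
\[ d(f(x),f(y))\ge v(x,y)-\eps\, d(x,y)\qquad\text{for all }x,y. \]
\end{theorem}

Section \ref{sec:maps} describes a family of maps $f$, indexed by infinitely many
permutations which can be chosen independently. Section \ref{sec:folds} expresses
the loss of distance in terms of folds. We then choose the permutations at random.
Section \ref{sec:closed} shows that non-trivial elements fix few vertices, and
Section \ref{sec:deep} deduces that a fold is unlikely to propagate far. The
weighted count is carried out in Section \ref{sec:sequences}.

Several ingredients have earlier sources. Random automorphisms of trees, and the
sparseness of their fixed sets, were studied by Ab\'ert and Vir\'ag \cite{AbVi05};
see also Ab\'ert and Glasner \cite{AbGl09}. Looking for an edge which a path
traverses only once is a standard device in the study of random covers of graphs,
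in the tradition of Broder and Shamir \cite{BrSh87}. Lemma \ref{lem:frame} uses
Stallings' proof of Marshall Hall's theorem \cite{Sta83}.

Our actions are not algebraic. We do not obtain discrete surface subgroups in
products of groups $\mathrm{PGL}_2$ over non-archimedean local fields, and we do
not show that our groups lie in lattices. The proof also does not cover cube
complexes of higher dimension.

\section{Preliminaries}

\subsection{Square complexes}

We refer to \cite{BrWi99,Wis12} for background. A square complex is \emph{VH} if
its edges are divided into \emph{vertical} and \emph{horizontal} ones so that the
two kinds alternate around each square. Its vertex links are then bipartite graphs,
and it is \emph{non-positively curved} if these graphs have no multiple edges.

Throughout, $X$ is a compact connected non-positively curved VH complex,
$G=\pi_1(X,x_0)$, and $N\ge4$ is an upper bound for the number of oriented edges of
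$X$. Edges and paths are oriented, and $\bar w$ is the reverse of $w$. When we count
how often a path traverses an edge, we count both directions. We write $|w|$ for
the length of a path and $v(w)$ for its number of vertical edges.

A horizontal edge $a$ and a vertical edge $e$ with the same initial vertex form a
corner of at most one square. If they do, we say that they \emph{span a square},
and we denote the opposite sides by $a'$ and $e'$, so that the square is bounded by
the paths $ae'$ and $ea'$.

A path in $X$, or in a cover of $X$, is called \emph{geodesic} if its lifts to
$\tX$ are geodesics of the $1$-skeleton. A closed path is \emph{essential} if its
image in $X$ is not null-homotopic. A non-empty closed geodesic path is essential.

\begin{fact}[\cite{Sag95}]\label{fact:geodesic}
A path in $\tX$ is geodesic if and only if it crosses no hyperplane twice.
\end{fact}

\begin{fact}[{see \cite[Chapter 3]{Wis12}}]\label{fact:convex}
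Let $Y$ be a subcomplex of a cover of $X$, which contains every square that has two
adjacent sides in $Y$. Then the universal cover of each component of $Y$ embeds in
$\tX$ as a convex subcomplex. Hence every path in $Y$ is homotopic in $Y$, relative
to its endpoints, to a geodesic path.
\end{fact}

In particular, horizontal paths without backtracking are geodesic.

\subsection{Concentration}

\begin{fact}[McDiarmid \cite{McD89}]\label{fact:mcd}
Let $Y$ be a real function of at most $m$ independent random variables, and suppose
that changing one variable changes $Y$ by at most $c$. Then for $\lambda>0$,
\[ \Prob(Y\ge \mathbb EY+\lambda)\le \exp\bigl(-2\lambda^2/(mc^2)\bigr). \]
\end{fact}

\section{Maps to regular trees}\label{sec:maps}

We place a rooted copy of $T_{q+1}$ over each vertex of $X$, and an isomorphism of
trees over each edge. Horizontal edges will preserve the root, and vertical edges
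will move it to a neighbour. The squares of $X$ prescribe the horizontal
isomorphisms on some branches, in terms of their behaviour closer to the root. On
all the other branches there is no constraint.

Fix $q\ge2$ and put $\Sigma=\{1,\dots,q\}$.

\begin{definition}
A \emph{frame} consists of:
\begin{itemize}
\item for each vertex $x$ of $X$, a set $D_x$ of size $q+1$ which contains the
vertical edges starting at $x$;
\item for each horizontal edge $a$ from $x$ to $y$, a bijection
$\pi_a:D_x\to D_y$, such that $\pi_{\bar a}=\pi_a^{-1}$, and $\pi_a(e)=e'$ whenever
$a$ and $e$ span a square;
\item for each vertical edge $e$ starting at $x$, a bijection
$\nu_e:D_x\setminus\{e\}\to\Sigma$.
\end{itemize}
\end{definition}

Fix a frame. Let $T_x$ be the tree whose vertices are the empty word $\rt$, called
the \emph{root}, and the words $\delta s$, where $\delta\in D_x$ and $s$ is a
possibly empty word in $\Sigma$. A non-empty word $z$ is joined to its
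\emph{parent} $z^-$, obtained by deleting the last letter. The \emph{level} of a
word is its length. The tree $T_x$ is $(q+1)$-regular.

For a vertical edge $e$ from $x$ to $y$, define $\rho_e:T_x\to T_y$ by
\[ \rt\mapsto\bar e,\qquad
\delta s\mapsto \bar e\,\nu_e(\delta)\,s\quad(\delta\ne e),\qquad
e\mapsto\rt,\qquad
e\,i\,s\mapsto\nu_{\bar e}^{-1}(i)\,s\quad(i\in\Sigma). \]
This is an isomorphism of trees, with inverse $\rho_{\bar e}$.

\begin{definition}
Let $a$ be a horizontal edge starting at $x$, and let $z\in T_x$ be non-empty. The
pair $(a,z)$ is \emph{bound} if the first letter of $z$ is a vertical edge which
spans a square with $a$. Otherwise it is \emph{free}.
\end{definition}

Choose a preferred orientation of each horizontal edge. For each free pair $(a,z)$
with $a$ preferred, choose a permutation $\sigma(a,z)\in\Sym(\Sigma)$. We call
these permutations the \emph{variables}. The level of the variable $\sigma(a,z)$ is
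the level of $z$.

For horizontal edges $a$ we define $\rho_a$ by induction on the level:
\[ \rho_a(\rt)=\rt,\qquad \rho_a(\delta)=\pi_a(\delta),\qquad
\rho_a(z\,i)=\rho_a(z)\;\sigma(a,z)(i)\quad (z\neq\rt). \]
The permutations which are not variables are given by the following rules. If
$(a,z)$ is free and $a$ is preferred, then
$\sigma(\bar a,\rho_a(z))=\sigma(a,z)^{-1}$. This covers the remaining free pairs,
because $(a,z)$ is bound exactly when $(\bar a,\rho_a(z))$ is. If $(a,z)$ is bound
and $z$ begins with $e$, then
\begin{equation}\label{eq:bound}
\sigma(a,z)=
\begin{cases}
\nu_{\bar e'}\circ\pi_{a'}\circ\nu_{\bar e}^{-1} & \text{if } z=e,\\
\sigma(a',\rho_e(z)) & \text{otherwise.}
\end{cases}
\end{equation}
The first line makes sense because $\pi_{a'}(\bar e)=\bar e'$. In the second line,
$\rho_e(z)$ has smaller level than $z$. Each $\rho_a$ is an isomorphism of rooted
trees.

\begin{lemma}\label{lem:flat}
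If $a$ and $e$ span a square then $\rho_{e'}\rho_a=\rho_{a'}\rho_e$. Moreover
$\rho_{\bar a}=\rho_a^{-1}$ for every horizontal edge $a$.
\end{lemma}

\begin{proof}
On words beginning with $e$, the first identity follows from \eqref{eq:bound} by
induction on the level. Applied to the corner $(a',\bar e)$ of the same square,
this gives $\rho_{\bar e'}\rho_{a'}=\rho_a\rho_{\bar e}$ on words beginning with
$\bar e$. These are the images under $\rho_e$ of all the words which do not begin
with $e$, so the first identity holds everywhere.

We prove $\rho_{\bar a}\rho_a(z)=z$ by induction on the level. If $z=\rt$ or
$(a,z)$ is free, it holds by construction. If $(a,z)$ is bound and $z$ begins with
$e$, then the first identity gives
$\rho_{\bar a}\rho_a(z)=\rho_e^{-1}\rho_{\bar a'}\rho_{a'}\rho_e(z)$, and
$\rho_e(z)$ has smaller level than $z$.
\end{proof}

For a path $w=w_1\cdots w_\ell$ put $\rho_w=\rho_{w_\ell}\cdots\rho_{w_1}$. By
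Lemma \ref{lem:flat} this depends only on the homotopy class of $w$. So $G$ acts on
$T_{x_0}$ by $g\cdot z=\rho_g^{-1}(z)$. Viewing the vertices of $\tX$ as homotopy
classes of paths starting at $x_0$, we get an equivariant map
\[ f([w])=\rho_w^{-1}(\rt). \]
It sends the endpoints of a horizontal edge to the same vertex, and those of a
vertical edge to adjacent vertices.

We will study $f$ through the cover $\cS\to X$ whose fibre over $x$ is the vertex
set of $T_x$, and in which the lift of a path $w$ at $z$ ends at $\rho_w(z)$. Let
$\cS^+$ be the subcomplex spanned by the vertices of positive level. Its horizontal
edges are the pairs $(a,z)$ above, so each of them is free or bound. The following
properties are read off from the definitions.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S:level} Horizontal edges of $\cS$ preserve the level. The lift of a
vertical edge $e$ at $z$ descends one level if $z$ begins with $e$. Otherwise it
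ascends one level, and ends at a word beginning with $\bar e$. It follows that the
subcomplex spanned by an interval of levels satisfies the hypothesis of Fact
\ref{fact:convex}.

\item\label{S:children} Each edge of $\cS^+$ carries a permutation $\sigma$ of
$\Sigma$, which is the identity if the edge is vertical. If the edge lies over $w$
and goes from $z$ to $z'$, then $\rho_w(z^-)=(z')^-$ and
$\rho_w(zi)=z'\sigma(i)$. So a path $\gamma$ in $\cS^+$ has a \emph{parent} in
$\cS$ and $q$ \emph{children} in $\cS^+$, all lying over the same path of $X$.
Iterating, it has $q^r$ \emph{$r$-descendants}, which occupy distinct vertices at
each time. The parent of a closed path is closed. The children of a free edge are
free, and those of a bound edge are bound.

\item\label{S:source} A bound edge $(a,z)$ of level at least $2$ is the upper side
of a square of $\cS^+$, and the lower side $(a',\rho_e(z))$ carries the same
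permutation. Starting from any horizontal edge of $\cS^+$ and moving down in this
way as long as possible, we reach its \emph{source}. The source is either free, in
which case its permutation is a variable or the inverse of one, or bound of level
$1$, in which case its permutation is given by the frame. An edge which is not its
own source has larger level than its source.
\end{enumerate}

The \emph{height} $\hgt(\gamma)$ of a path in $\cS$ is the largest level that it
visits. A \emph{top edge} of $\gamma$ is a free edge of $\gamma$ of level
$\hgt(\gamma)$. By \ref{S:source}, a top edge is not the source of any other edge
of $\gamma$.

\section{Folds and excursions}\label{sec:folds}

If the path $w$ lifts to a path from $x$ to $y$ in $\tX$, then $d(f(x),f(y))$ is
the level of $\rho_w(\rt)$. Thus $f$ loses distance when the lift of a geodesic to
$\cS$ goes up and then comes down.

\begin{definition}
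An \emph{excursion} is a geodesic path $u$ in $X$, of length at least $2$, whose
lift to $\cS$ at the root ends at level $0$ and has all its interior vertices at
positive level. Its \emph{depth} is the height of this lift. A path is
\emph{balanced} if it is a concatenation, possibly empty, of horizontal edges and
excursions.
\end{definition}

\begin{remark}
The first and last edges of an excursion cross two distinct hyperplanes of $\tX$
which are identified by $f$. If the depth is one, they form an elementary foldable
pair in the sense of \cite{BeLa18} for the tree dual to the vertical edges. A pair
of depth $n$ can be folded once the pairs of smaller depth between its members have
been folded.
\end{remark}

Suppose that a lift of a geodesic path starts and ends at level $n$ and never goes
below it. Then the path is balanced. Indeed, cut it at its visits to level $n$, and
take the parent of each piece $n$ times.

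\begin{lemma}\label{lem:loss}
If $v(u)\le\eps|u|$ for every excursion $u$, then
$d(f(x),f(y))\ge v(x,y)-\eps\,d(x,y)$ for all vertices $x,y$ of $\tX$.
\end{lemma}

\begin{proof}
Let $w$ be the image in $X$ of a geodesic from $x$ to $y$. Its lift at the root
ends at level $n=d(f(x),f(y))$. Cutting at the last visits to the levels
$0,\dots,n-1$, we write $w=b_0e_1b_1\cdots e_nb_n$, where the $e_i$ are vertical
edges and the $b_i$ are balanced. Hence $v(w)\le n+\eps|w|$.
\end{proof}

The next lemma says that a geodesic cannot turn downwards without passing through a
free edge.

\begin{lemma}\label{lem:peak}
Let a geodesic path in $\cS$ consist of an ascending edge, a horizontal path, and a
descending edge. Then the horizontal path contains a free edge.
\end{lemma}

\begin{proof}
Let the two vertical edges lie over $e_1$ and $e_2$. By \ref{S:level}, the
horizontal path goes from a word beginning with $\bar e_1$ to a word beginning with
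$e_2$. If all its edges were bound, the first letters of its vertices would be the
vertical sides of a strip of squares from $\bar e_1$ to $e_2$. A lift of the path
to $\tX$ would then cross a hyperplane twice, contrary to Fact
\ref{fact:geodesic}.
\end{proof}

Excursions of depth one depend only on the frame, and we can make them long.

\begin{lemma}\label{lem:frame}
For every $L$ and every sufficiently large $q$, there is a frame for which all
excursions of depth one have length at least $L$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph formed by the vertices and the horizontal edges of $X$.
Let $\Lambda$ be the graph whose vertices are the oriented vertical edges of $X$,
with an edge over $a$ from $e$ to $e'$ whenever $a$ and $e$ span a square. Taking
initial vertices gives an immersion $\Lambda\to\Gamma$.

Repeat the following operation $L$ times: at every vertex, attach an edge ending at
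a new vertex for each edge of $\Gamma$ which has no lift there. The result is a
finite graph immersed in $\Gamma$. For large $q$ we may add isolated vertices so
that every fibre has $q+1$ points. The edges over each edge of $\Gamma$ form a
partial bijection of fibres, which we extend to a bijection. We get a cover of
$\Gamma$. Let $D_x$ and $\pi_a$ be its fibres and bijections, and choose the
$\nu_e$ arbitrarily.

This cover is the part of $\cS$ of level $1$, and $\Lambda$ contains exactly its
bound edges. The horizontal part of an excursion of depth one gives a path in the
cover which does not backtrack and has both ends in $\Lambda$. By Lemma
\ref{lem:peak} it leaves $\Lambda$. It must then run outwards through an attached
tree for $L$ steps.
\end{proof}

\section{Closed paths}\label{sec:closed}

From now on the frame is fixed, and the variables are independent and uniformly
distributed in $\Sym(\Sigma)$. Let $\cF_n$ be the finite $\sigma$-algebra generated
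by the variables of level less than $n$. It determines the part of $\cS$ of level
at most $n$. The variables on the free edges of level $n$ are independent of
$\cF_n$.

For a closed path $\gamma$ in $\cS^+$, let $\cl_r(\gamma)$ be the number of its
closed $r$-descendants. By \ref{S:children}, this number does not change under free
homotopy in $\cS^+$. We will show that for essential paths it is much smaller than
$q^r$. Put
\[ M(\gamma,r)=|\gamma|+\hgt(\gamma)+r+q. \]
Call a path \emph{loose} if it traverses one of its top edges exactly once.

\begin{lemma}\label{lem:loose}
If $q$ is large enough in terms of $N$, then the following holds with probability
at least $1/2$. For every closed path $\gamma$ in $\cS^+$ and every $s\ge0$, the
loose closed $s$-descendants of $\gamma$ have in total at most
$2\cl_s(\gamma)+M(\gamma,s)^7$ closed children.
\end{lemma}

\begin{proof}
Fix a path of length $\ell$ in $X$, an initial vertex for its lift $\gamma$, and
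integers $h,s$. Put $M=\ell+h+s+q$. Condition on $\cF_{h+s}$, and suppose that
$\gamma$ is a closed path in $\cS^+$ of height $h$. Its loose closed
$s$-descendants are then determined. Let $n$ be their number, which we may assume
to be positive, and let $Y$ be the total number of their closed children.

The closed children of one of these paths correspond to the fixed points of the
product of the permutations along it. Some variable of level $h+s$ occurs exactly
once in this product. So the product is uniformly distributed, and has one fixed
point on average. Thus $\mathbb EY=n$.

The function $Y$ depends on at most $\ell n$ variables of level $h+s$. Each of them
belongs to an edge which lies on at most $\ell$ of the descendants, one for each
time. So changing it changes $Y$ by at most $\ell q$. Apply Fact \ref{fact:mcd}
with $\lambda=n+M^7$. Since $\lambda^2\ge4nM^7$ and $\ell n(\ell q)^2\le nM^5$, we
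get
\[ \Prob(Y\ge 2n+M^7)\le \exp(-8M^2). \]

For a given $M$ there are at most $(N+1)^M(M+1)^{M+1}$ choices of the path in $X$,
the initial vertex and $s$, and these determine $h$. The sum of
$(N+1)^M(M+1)^{M+1}\exp(-8M^2)$ over $M\ge q$ tends to $0$ as $q\to\infty$.
\end{proof}

A closed path which is not loose may have $q$ closed children. But if it repeats an
edge, then it contains a closed path of at most half its length. This allows an
induction with logarithmically many steps.

\begin{proposition}\label{prop:closed}
Assume the conclusion of Lemma \ref{lem:loose}. Let $\gamma$ be an essential closed
path in $\cS^+$, and let $\kappa,r\ge0$ be integers with $|\gamma|<2^\kappa$. Then
\begin{equation}\label{eq:closed}
\cl_r(\gamma)\le N^r\,M(\gamma,r)^{10\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $M$. We show by induction on $\kappa$ that
$\cl_r(\gamma)\le N^rM^{10\kappa}$ whenever $M(\gamma,r)\le M$. For $\kappa=0$
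there are no such paths. Let $\kappa\ge1$ and put $B=M^{10(\kappa-1)}$.

Call a non-empty closed path \emph{taut} if all its cyclic permutations are
geodesic. Replace $\gamma$ by a closed path which is freely homotopic to it within
the levels $1,\dots,\hgt(\gamma)$, has least length, and subject to this has least
height. By Fact \ref{fact:convex} it is taut. If it has a vertical edge, then it
has a top edge by Lemma \ref{lem:peak}. So if it has no top edge, it is horizontal
and all its edges are bound. In that case it lies at level $1$, since otherwise the
squares of \ref{S:source} would give a homotopy to the level below. It is therefore
enough to treat the following two cases.

\smallskip
\emph{Case 1: $\gamma$ is taut and has a top edge.}
Let $s<r$. A closed $s$-descendant of $\gamma$ which is not loose traverses some
edge twice. Since it does not backtrack, it visits some vertex at two times which
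are distinct modulo $|\gamma|$. The shorter of the two cyclic arcs between these
times is closed, and has length less than $2^{\kappa-1}$. The corresponding arc of
$\gamma$ is closed as well, and it is essential because $\gamma$ is taut. There are
at most $M^2$ arcs, and a descendant of $\gamma$ is determined by its restriction
to any one of them. By induction, at most $M^2BN^s$ closed $s$-descendants are not
loose. Hence
\[ \cl_{s+1}(\gamma)\le2\cl_s(\gamma)+M^7+qM^2BN^s
\le 2\cl_s(\gamma)+2M^7BN^s. \]
As $\cl_0(\gamma)=1$ and $N\ge4$, this gives $\cl_r(\gamma)\le M^7BN^r$.

\smallskip
\emph{Case 2: $\gamma$ is taut, lies at level $1$, and has only bound edges.}
We show by induction on $r$ that $\cl_r(\gamma)\le(1+rqM^7B)N^r$. This is clear for
$r=0$. Each closed child of $\gamma$ is homotopic, across the squares of
\ref{S:source}, to a closed horizontal path of the same length at level $1$. The
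latter path has no cyclic backtracking, because a square is determined by a corner,
and so it is taut. Distinct children give paths with distinct initial vertices in a
single set $D_x$. At most $N$ of these initial vertices are vertical edges of $X$.
So at most $N$ of the paths fall under Case 2, and the others fall under Case 1.
Therefore
\[ \cl_r(\gamma)\le N\bigl(1+(r-1)qM^7B\bigr)N^{r-1}+qM^7BN^{r-1}
\le(1+rqM^7B)N^r. \]

In both cases $\cl_r(\gamma)\le M^{10}BN^r$, as required.
\end{proof}

Let $\cG_n$ be the event that \eqref{eq:closed} holds for all $\gamma,\kappa,r$ as
in the proposition with $\hgt(\gamma)+r\le n$. Then $\cG_n\in\cF_n$. The event
$\cG=\bigcap_n\cG_n$ has probability at least $1/2$ when $q$ is large, for every
frame.

\section{Deep folds}\label{sec:deep}

For an excursion to be the middle part of a much deeper one, a prescribed
descendant of its lift must have a prescribed endpoint. For a loose path the
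probability of this drops by a factor of $q$ in each generation. Here we prove a
comparable estimate for all geodesic paths.

Let $w$ be a geodesic path of length $\ell$ in $X$, and let $0\le t<k$ be integers.
Let $z$ and $z'$ be vertices of $\cS$ of level greater than $t$, lying over the
initial and terminal vertices of $w$. For $0\le j\le t$, let $z_j$ and $z'_j$ be
obtained from them by deleting the last $t-j$ letters, and let $\gamma_j$ be the
lift of $w$ at $z_j$. Let $E\in\cF_k$ be the event that $\gamma_0$ lies in $\cS^+$,
has height $k$, and has a top edge. On $E$, the path $\gamma_j$ is a
$j$-descendant of $\gamma_0$, and it is determined by $\cF_{k+j}$.

\begin{proposition}\label{prop:deep}
Let $q\ge N^2$, $M=\ell+k+t+q$ and $\kappa=\lfloor\log_2\ell\rfloor+1$. On the
event $E$,
\[ \Prob\bigl(\cG\text{ holds and }\rho_w(z)=z'\bigm|\cF_k\bigr)
\le M^{15\kappa^2}q^{-t/4}. \]
\end{proposition}

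\begin{proof}
Choose a top edge of $\gamma_0$. Having chosen a top edge of $\gamma_j$, choose
among its children on $\gamma_{j+1}$ one which is traversed the least number of
times. Let $I_j\subseteq\{1,\dots,\ell\}$ be the set of times at which $\gamma_j$
traverses the chosen edge. Then $I_{j+1}$ is either equal to $I_j$, or is a
non-empty subset of at most half its size. So $\{0,\dots,t\}$ is divided into at
most $\kappa$ intervals on which $I_j$ is constant. We call them \emph{runs}. For
each run, record its first element and the two smallest elements $i<i'$ of $I_j$,
with $i'=\infty$ if $I_j$ is a singleton. There are at most $M^{3\kappa}$ possible
records.

Fix a record, and one of its runs $[j_0,j_1]$ with its times $i,i'$. For $j$ in the
run, let $A_j\in\cF_{k+j}$ be the event that
\begin{itemize}
\item $E$ holds and $\gamma_j$ ends at $z'_j$, and
\item the $i$-th edge of $\gamma_j$ is a top edge, whose first traversal is at time
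$i$ and whose second is at time $i'$ (there being no second one if $i'=\infty$).
\end{itemize}
Put $A=A_{j_0}\cap\dots\cap A_{j_1}\cap\cG_{k+j_1}$, which belongs to
$\cF_{k+j_1}$, and put $m=\lfloor(j_1-j_0)/2\rfloor$.

\begin{claim}\label{claim:run}
$\Prob(A\mid\cF_{k+j_0})\le2M^{10\kappa}(N/q)^m$.
\end{claim}

Let us first deduce the proposition. If $\cG$ holds and $\rho_w(z)=z'$, then for
some record the events $A$ of all its runs occur. Conditioning successively, we may
multiply the bounds of the claim. The sum of the numbers $m$ over the runs is at
least $t/2-\kappa$. Since $N/q\le q^{-1/2}$, the probability in question is at most
\[ M^{3\kappa}\,(2M^{10\kappa})^{\kappa}\,(N/q)^{t/2-\kappa}
\le M^{10\kappa^2+5\kappa}\,q^{-t/4}\le M^{15\kappa^2}q^{-t/4}. \]

We turn to the claim. Condition on $\cF_{k+j_0}$. We may assume that $A_{j_0}$
holds and that $m\ge1$. For $j$ in the run, let $c_j$ be the $i$-th edge of
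$\gamma_j$ and let $y_j$ be its terminal vertex. Being a descendant of $c_{j_0}$,
the edge $c_j$ is a top edge of $\gamma_j$, and it is not traversed before time $i$
or strictly between the times $i$ and $i'$.

For $j<j_1$, let $\cF'_j$ be obtained from $\cF_{k+j}$ by also revealing all the
variables of level $k+j$ except that of $c_j$. By \ref{S:source}, it determines the
permutation on every edge of $\gamma_j$ other than $c_j$. Consequently:
\begin{itemize}
\item[$(*)$] The initial vertex of $c_{j+1}$ is determined by $\cF'_j$. Given
$\cF'_j$, the vertex $y_{j+1}$ is uniformly distributed among the $q$ children of
$y_j$.
\end{itemize}
If $i'<\infty$, then the $i$-th and $i'$-th edges of $w$ are equal or opposite. So
there are three cases.

\smallskip
\emph{Case 1: $i'=\infty$.}
After time $i$ the path $\gamma_j$ avoids $c_j$. Given $\cF'_j$, at most one value
of $y_{j+1}$ makes $\gamma_{j+1}$ end at $z'_{j+1}$. By $(*)$, the probability of
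$A$ is at most $q^{-(j_1-j_0)}$.

\smallskip
\emph{Case 2: the two traversals have the same direction.}
For $A_{j+1}$ to occur, the part of $\gamma_{j+1}$ strictly between the times $i$
and $i'$ must lead from $y_{j+1}$ to the initial vertex of $c_{j+1}$. Given
$\cF'_j$, this happens for at most one value of $y_{j+1}$. We get the same bound as
in Case 1.

\smallskip
\emph{Case 3: the two traversals have opposite directions.}
Let $\beta_j$ be the part of $\gamma_j$ strictly between the times $i$ and $i'$. It
starts at $y_j$ and avoids $c_j$, and it is a non-empty geodesic path because $w$
is geodesic. On $A$ all the paths $\beta_j$ are closed. Proposition
\ref{prop:closed} says that few descendants of $\beta_{j_0}$ are closed, and $(*)$
says that we follow a random one. To combine these statements we need them to
involve different variables.

Put $j_*=j_0+m$, and let $\cD$ be the set consisting of $c_{j_*}$ and all its
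descendants, taken without orientation. These are free edges of level at least
$k+j_*$. Let $O$ be the event that, for some $j$ with $j_*\le j<j_1$, a horizontal
edge of $\beta_j$ has its source in $\cD$. We will show that
\begin{equation}\label{eq:two}
\Prob(O)\le\ell q^{-m}\qquad\text{and}\qquad
\Prob(A\setminus O)\le M^{10\kappa}(N/q)^m,
\end{equation}
which proves the claim.

For the first inequality, fix a time $p$ with $i<p<i'$ at which $w$ is horizontal.
Let $b_{j_0}$ be the source of the $p$-th edge of $\gamma_{j_0}$. Let $\alpha$ be
the path which follows $\beta_{j_0}$ up to the initial vertex of that edge, and
then descends vertically to the initial vertex of $b_{j_0}$. Let $b_j$ be the last
edge of the descendant of $\alpha b_{j_0}$ which starts at $y_j$. By \ref{S:source},
the $p$-th edge of $\gamma_j$ has the same source as $b_j$.

Suppose that this source lies in $\cD$ for some $j<j_1$. If $b_{j_0}$ were bound,
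it would have level $1$, and $b_j$ would have level at most $t<k$, which is too
low. So $b_{j_0}$ is free, and $b_j$ is its own source. Write the level of
$b_{j_0}$ as $k+j_0-g$. Note that $g\ge0$ is determined by $p$ and
$\cF_{k+j_0}$. From $b_j\in\cD$ we get $j_*+g\le j<j_1$, and taking parents,
\begin{equation}\label{eq:lag}
b_{s+g}=c_s\quad\text{as unoriented edges, for all }j_0\le s\le j_*.
\end{equation}
If $g=0$, then $b_{j_0}$ is the $p$-th edge of $\gamma_{j_0}$ itself, and
\eqref{eq:lag} contradicts the fact that $\beta_{j_0}$ avoids $c_{j_0}$. So
$g\ge1$.

Now let $j_0<s\le j_*$. The edge $c_s$ and the equalities \eqref{eq:lag} with
smaller indices are determined by $\cF_{k+s+g-1}$. Since $\alpha$ avoids $c_{j_0}$,
given $\cF'_{s+g-1}$ the edge $b_{s+g}$ is an injective function of $y_{s+g}$. By
$(*)$, the equality $b_{s+g}=c_s$ has conditional probability at most $1/q$. So
\eqref{eq:lag} has probability at most $q^{-m}$. Summing over $p$ gives the first
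inequality in \eqref{eq:two}.

For the second inequality, put $r=j_1-j_*\ge m$. Condition on $\cF_{k+j_*}$, which
determines $\cD$, and on all the variables which do not belong to edges of $\cD$.
Call a path \emph{clear} if none of its horizontal edges has its source in $\cD$.
Starting from $\beta_{j_*}$, form $r$ successive generations by taking all the
children of the clear paths of the previous generation. Let $Y$ be the set of
initial vertices of the closed paths in the last generation. The sources of the
edges of a path can be read from its vertices and the frame, and the children of a
clear path do not involve the variables of $\cD$. So $Y$ is determined by the
conditioning.

On $A\setminus O$ we have $y_{j_1}\in Y$. On this event $\beta_{j_*}$ is closed and
essential, and $\cG_{k+j_1}$ holds, so we also have
$|Y|\le\cl_r(\beta_{j_*})\le N^rM^{10\kappa}$. Finally, reveal the variables of
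$\cD$ level by level, leaving that of $c_j$ until last at level $k+j$. As in $(*)$,
each $y_{j+1}$ is a uniformly distributed child of $y_j$. So $y_{j_1}$ is uniformly
distributed on a set of size $q^r$, and the probability of $A\setminus O$ is at
most $M^{10\kappa}(N/q)^r$.
\end{proof}

We will use the proposition in a form whose constants do not depend on $q$.

\begin{corollary}\label{cor:deep}
For each $0<\theta<1$ there is $C=C(\theta)$ such that, if
$q\ge\max(N^2,\theta^{-12})$, the conditional probability in Proposition
\ref{prop:deep} is at most
\[ \theta^{3t}\exp\bigl(C\log^3(\ell+k+t)\bigr). \]
\end{corollary}

\begin{proof}
Call this probability $P$. Choose $0<\tau\le1$ with $q^\tau=\theta^{-12}$. Since
$P\le1$ and $M\le q(\ell+k+t)$, we have
$P\le P^\tau\le\bigl(\theta^{-12}(\ell+k+t)\bigr)^{15\kappa^2}\theta^{3t}$.
\end{proof}

\section{Folding sequences}\label{sec:sequences}

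We can now control the folds of all depths. We give each excursion a weight which
exceeds $1$ if the excursion has too many vertical edges, and show that the total
weight can be kept below $1$.

\begin{proposition}\label{prop:sequence}
Let $\eps>0$. For every sufficiently large $q$ there are a frame and values of the
variables for which every excursion $u$ satisfies $v(u)\le\eps|u|$.
\end{proposition}

\begin{proof}
Put
\[ \xi=\frac1{8N},\qquad \eta=\xi^{-1/\eps},\qquad \theta=\frac1{16\eta^2},\qquad
\xi_n=\Bigl(1+\frac1n\Bigr)\xi. \]
The \emph{$n$-weight} of a path is $\omega_n(u)=\xi_n^{|u|}\eta^{v(u)}$. It is
multiplicative under concatenation, and
\begin{equation}\label{eq:slack}
\omega_n(u)=(1-n^{-2})^{|u|}\,\omega_{n-1}(u).
\end{equation}
Let $Z_n$ be the total $n$-weight of the excursions of depth $n$. Let
$\cH_n\in\cF_n$ be the event that $Z_j\le\theta^j$ for all $1\le j\le n$. If all
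the events $\cH_n$ occur, then every excursion satisfies
$\xi^{|u|}\eta^{v(u)}\le1$, that is, $v(u)\le\eps|u|$. So it suffices to show that,
for a suitable frame, they all occur with positive probability.

\smallskip
\emph{Decomposing excursions.}
Let $u$ be an excursion of depth $n$, and let $1\le t<n$. Choose a time at which
its lift is at level $n$. Cut $u$ at the last visits to the levels $0,\dots,t$
before this time, and at the first visits to them after it. We get
\begin{equation}\label{eq:decomp}
u=(e_1b_1\cdots e_tb_t)\;u'\;(b'_te'_t\cdots b'_1e'_1).
\end{equation}
Here $u'$ is an excursion of depth $n-t$, the $e_i,e'_i$ are vertical edges, and
the $b_i,b'_i$ are concatenations of horizontal edges and excursions of depth less
than $n$. We call these last excursions the \emph{side excursions}. Any expression
of this form will be called a \emph{candidate}. A candidate \emph{succeeds} if it
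arises from an excursion of depth $n$ by the cutting just described.

Assume $\cH_{n-1}$, and use $(n-1)$-weights. The horizontal edges have total weight
at most $2N\xi=1/4$. The excursions of depth less than $n$ have total weight at
most $\sum_{j\ge1}\theta^j\le1/4$. So the possible factors $b_i$ have total weight
at most $2$. The vertical edges have total weight at most $\eta/4$. Hence the
possible factors $e_ib_i$ have total weight at most $\eta$, and the same is true of
$b'_ie'_i$. Taking $t=1$, we find that
\begin{equation}\label{eq:crude}
Z_n\le\eta^2Z_{n-1}\qquad\text{on }\cH_{n-1}.
\end{equation}

\smallskip
\emph{Large depths.}
Let $n\ge8$, $t=\lfloor n/4\rfloor$ and $k=n-t+1$, so that $3t\le k\le n-1$. Assume
that $q\ge\max(N^2,\theta^{-12})$.

Consider first the candidates which have a side excursion of depth at least $2t$.
On $\cH_{n-1}$, the possible factors $b_i$ containing such an excursion have total
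weight at most $2\cdot2\theta^{2t}\cdot2$. There are $2t$ positions for this
factor. So these candidates have total weight at most
\[ 2t\cdot4\theta^{2t}\cdot\eta^{2t}\,\theta^{n-t}
=8t\,16^{-t}\,\theta^n\le\theta^n/2. \]
It does not matter which of them succeed.

Call the other candidates \emph{shallow}, and let $Z'_n$ be the total $n$-weight of
the shallow candidates which succeed. The set of shallow candidates is determined
by $\cF_k$, and on $\cH_k$ its total $(n-1)$-weight is at most
$\eta^{2t}\theta^{n-t}$.

Suppose that the shallow candidate \eqref{eq:decomp} succeeds. Lift the first
bracket, and the reverse of the last bracket, at the root. These lifts have height
less than $3t\le k$, and they end at vertices $z$ and $z'$ of level $t$. The lift
of $u'$ at the first letter of $z$ lies in $\cS^+$ and has height $k$, and by Lemma
\ref{lem:peak} it has a top edge. These conditions, and the vertices $z$ and $z'$
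when the conditions hold, are determined by $\cF_k$. In addition we must have
$\rho_{u'}(z)=z'$.

We may therefore apply Corollary \ref{cor:deep} on each atom of $\cF_k$, with
$w=u'$ and with $t-1$ in place of $t$. Since $|u|\ge2n$, we have
$|u'|+k+(t-1)=|u'|+n\le2|u|$. So the conditional probability that $\cG$ holds and
the candidate succeeds is at most $\theta^{3(t-1)}\exp(C\log^3(2|u|))$. Put
\[ R_n=\sup_{\ell\ge1}\;(1-n^{-2})^{\ell}\exp\bigl(C\log^3(2\ell)\bigr). \]
Considering $\ell\le n^4$ and $\ell>n^4$ separately, we see that
$R_n\le\exp(C'\log^3n)$, where $C'$ depends only on $C$. By \eqref{eq:slack},
\[ \mathbb E\bigl[Z'_n\,\mathbf 1_{\cG\cap\cH_k}\bigr]
\le\eta^{2t}\theta^{n-t}\,\theta^{3(t-1)}R_n\le\theta^{n}\,\theta^{t-3}R_n. \]
If $\cH_{n-1}$ holds and $\cH_n$ fails, then $Z'_n>\theta^n/2$. Markov's inequality
now gives
\[ \Prob\bigl((\cG\cap\cH_{n-1})\setminus\cH_n\bigr)
\le2\,\theta^{\lfloor n/4\rfloor-3}\exp(C'\log^3n). \]
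The right hand side is summable, and depends neither on $q$ nor on the frame.
Choose $n_0\ge8$ such that its sum over $n>n_0$ is less than $1/2$.

\smallskip
\emph{Small depths.}
Choose $L$ with $2\eta^{2n_0}4^{-L}\le\theta^{n_0}$. Let
$q\ge\max(N^2,\theta^{-12})$ be large enough for Lemma \ref{lem:loose}, and for
Lemma \ref{lem:frame} with this $L$. Use the frame given by Lemma \ref{lem:frame}.
An excursion of depth one has two vertical edges, so
\[ Z_1\le\eta^2\sum_{\ell\ge L}(2N\xi)^\ell\le2\eta^24^{-L}. \]
By \eqref{eq:crude} and induction, $Z_n\le2\eta^{2n}4^{-L}\le\theta^n$ for all
$n\le n_0$. Thus $\cH_{n_0}$ holds for all values of the variables. The event $\cG$
has probability at least $1/2$, and the probability that $\cG$ holds while some
$\cH_n$ fails is less than $1/2$. So with positive probability all the events
$\cH_n$ occur.
\end{proof}

\section{Undistorted actions}

It remains to deduce the statements of the introduction.

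\begin{proof}[Proof of Theorem \ref{thm:onetree}]
Take the frame and the variables given by Proposition \ref{prop:sequence}, and the
action and the map $f$ constructed from them in Section \ref{sec:maps}. The
required inequality is Lemma \ref{lem:loss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:onetree} with $\eps/2$ to get an action and a map $f_1$.
Apply it again, with the same $q$ and with the words ``vertical'' and
``horizontal'' exchanged, to get a second action and a map $f_2$. The map
$F=(f_1,f_2)$ is equivariant for the product action, and it sends edges to edges
and squares to squares. So it does not increase distances. Every edge of a geodesic
is vertical or horizontal, so adding the two inequalities gives
\[ d(F(x),F(y))=d(f_1(x),f_1(y))+d(f_2(x),f_2(y))\ge(1-\eps)\,d(x,y). \]
Since $G$ acts freely and cocompactly on $\tX$, the orbit maps to
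$T_{q+1}\times T_{q+1}$ are quasi-isometric embeddings, and the action is proper.
It is free because $G$, being the fundamental group of a finite aspherical complex,
is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
It suffices to exhibit compact non-positively curved VH complexes.

Start with a torus tiled by a large square grid. A double cover branched over
$2g-2$ vertices is an orientable surface of genus $g$. To get the non-orientable
surface of Euler characteristic $-n$, remove the interiors of $n$ disjoint closed
squares from the torus, and identify antipodal points on each boundary component.
In both cases the vertical and horizontal directions are preserved, and every link
is a cycle of length $4$, $6$ or $8$.

For a bipartite graph, take the Salvetti complex, and call a generator vertical or
horizontal according to its side of the bipartition.
\end{proof}

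\begin{proof}[Proof of Corollary \ref{cor:comm}]
Let $X$ be one of the surfaces just described, and let $\tilde x_0$ be the base
vertex of $\tX$. Let $C_1$ and $C_2$ be the stabilizers of $f_1(\tilde x_0)$ and
$f_2(\tilde x_0)$. They are commensurated because the trees are locally finite, and
$C_1\cap C_2$ is trivial because the action on the product is free. The horizontal
edges of $X$ form a finite graph in which every vertex has valence at least $2$.
The component containing $x_0$ therefore has infinite fundamental group. This group
injects into $G$ by Fact \ref{fact:convex}, and it lies in $C_1$. So $C_1$ is
infinite, and by symmetry so is $C_2$.
\end{proof}

\end{document}
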